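\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{invariant}{Invariant}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\A}{\mathcal{A}}

\begin{document}

\title{Worst-Case Deterministic Parallel Dynamic Minimum\\ Spanning Forest with Subpolynomial Work}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We present a deterministic EREW PRAM algorithm that maintains the minimum spanning forest (MSF) of an $n$-vertex graph under edge insertions and deletions in $O(\sqrt{\log n})$ worst-case time and $2^{O(\sqrt{\log n})}$ work per update. The previous bounds, due to Kopelowitz, Porat and Rosenmutter [SPAA 2018], were $O(\log n)$ time and $O(\sqrt n\log n)$ work. On a CRCW PRAM our algorithm takes constant time with $O(n^\epsilon)$ work.

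We also turn any sequential algorithm with worst-case update time $T$ into an EREW algorithm with $O(\log n/\log\log n)$ time and $(T\log n)^{O(1)}$ work. This gives polylogarithmic work with randomization. It also shows that deterministic polylogarithmic work is attainable in this parallel time if and only if it is attainable sequentially.
\end{abstract}

\section{Introduction}
An algorithm for the \emph{dynamic minimum spanning forest} (MSF) problem receives insertions and deletions of weighted edges in an undirected graph on $n$ vertices, and reports after each one how the MSF has changed. For a long time the best worst-case update time was $O(\sqrt n)$, obtained from Frederickson's algorithm~\cite{Fre} by sparsification~\cite{EGIN}. Nanongkai, Saranurak and Wulff-Nilsen~\cite{NSW} reached $n^{o(1)}$ with randomization, and Chuzhoy et al.~\cite{CGL} made this deterministic. Recently Meierhans, Probst Gutenberg and Yeh~\cite{MPY} obtained polylogarithmic worst-case time with randomization. Doing so deterministically is open.

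\paragraph{Dynamic MSF in the PRAM model.}
In the parallel problem updates still arrive one at a time, and each should be finished in at most logarithmic time with as little work as possible. On the EREW PRAM, with $O(\log n)$ time and $m$ edges, Das and Ferragina~\cite{DF} used $O(m^{2/3})$ work and Ferragina~\cite{Fer} used $O(n^{2/3}\log\frac mn)$. Kopelowitz, Porat and Rosenmutter~\cite{KPR} lowered the work to $O(\sqrt n\log n)$, and asked whether $O(\sqrt n)$ is possible. We know of no later improvement. The sequential advances do not give one directly, since their running time exceeds the time allowed for an update.

\paragraph{Our results.}
Our main theorem improves both the time and the work of~\cite{KPR}.

\begin{theorem}\label{thm:erew}
There is a deterministic EREW PRAM algorithm for dynamic MSF that uses $2^{O(\sqrt{\log n})}$ processors and has worst-case update time $O(\sqrt{\log n})$. The work per update is $2^{O(\sqrt{\log n})}$.
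\end{theorem}

Simulating the processors gives a sequential deterministic worst-case update time of $2^{O(\sqrt{\log n})}$, without the use of expanders. With concurrent memory access, more processors buy less time.

\begin{theorem}\label{thm:crcw}
There is a constant $c$ such that, for every $P$ with $2^{c\sqrt{\log n}}\le P\le n$, dynamic MSF has a deterministic common CRCW PRAM algorithm with $P$ processors and worst-case update time $O(\log n/\log P)$. In particular, for every fixed $\epsilon>0$, an update takes $O(1)$ time and $O(n^\epsilon)$ work.
\end{theorem}

The natural final goal is polylogarithmic work. Our third theorem shows that the only obstacle to it is the sequential problem. Say that a sequential algorithm \emph{has update time $T$} if, for every $k\le n^2$, it sets up an edgeless graph on $k$ vertices in $O(kT)$ time, and then reports the changes to the MSF in worst-case time $T$ per update while there are at most $k$ edges. A randomized algorithm need only succeed with probability $2/3$ on each fixed sequence of at most $2k$ updates.

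\begin{theorem}\label{thm:transfer}
If dynamic MSF has a sequential algorithm with update time $T$, then it has an EREW PRAM algorithm with $(T\log n)^{O(1)}$ processors and worst-case update time $O(\log n/\log\log n)$. If the sequential algorithm is deterministic, so is the parallel one. Otherwise the parallel algorithm succeeds with high probability on any polynomial number of updates, even against an adaptive adversary.
\end{theorem}

Theorem~1.1 of~\cite{MPY} gives a randomized algorithm with polylogarithmic worst-case update time that succeeds with high probability at each update. This yields the first part of the next statement. The second part follows from Theorem~\ref{thm:transfer} in one direction and from simulation in the other.

\begin{corollary}\label{cor}
Dynamic MSF has a randomized EREW PRAM algorithm with worst-case update time $O(\log n/\log\log n)$ and polylogarithmic work. A deterministic algorithm with these bounds exists if and only if a deterministic sequential algorithm with polylogarithmic worst-case update time exists (both with near-linear initialization).
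\end{corollary}

We do not settle whether such deterministic algorithms exist.

\paragraph{Dynamic MSF and dynamic connectivity.}
Our algorithms answer connectivity queries at the cost of an update. Schmidt and Schwentick~\cite{SS} maintain connectivity in constant time with $O(n^{1/2+\epsilon})$ work on a common CRCW PRAM, and with $\tilde O(\sqrt n)$ work on an arbitrary CRCW PRAM. Theorem~\ref{thm:crcw} improves both bounds.

\subsection{Algorithmic Overview}
\paragraph{Snapshots.}
We build on the core graph hierarchy of Meierhans and Probst Gutenberg~\cite{MP}, which was extended to MSF in~\cite{MPY}. Each level contracts parts of the spanning tree and sets aside most non-tree edges. The next level is therefore smaller and can be rebuilt more often. An edge that was set aside is \emph{released} when a deletion destroys the cycle that made it unnecessary. The key observation of~\cite{MP} is that a released edge acts as an insertion and causes no further releases, so the losses of the levels add up instead of multiplying.

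We store each level as a \emph{snapshot} of an earlier moment, built in the background from an older and larger snapshot. The structure of a finished snapshot never changes, so an update need not be pushed through the levels. Instead, many processors independently follow pointers through them and produce a short list that contains the edge entering or leaving the MSF.

\paragraph{The sieve.}
An edge can be set aside if it is the heaviest edge of a cycle. We need such cycles for almost all edges, with no edge on too many of them. We name the vertices by strings of $r$ digits and repeatedly join two walks that start at the same vertex, each time making the two ends agree in one more digit. After $r$ phases the walks are closed. Joining each walk to a \emph{lighter} neighbor in sorted order makes it a certificate for its own edge. On $\nu$ vertices this loses factors of $2^r$ and $\nu^{1/r}$, which balance at $2^{\sqrt{\log\nu}}$.

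\paragraph{Using a sequential algorithm.}
If the sieve stops after a constant number of phases, it splits the graph into many small instances, and each can be given to a sequential algorithm on its own processor. An instance falls behind when it receives a deletion, but only a few are behind at any moment. We place every edge in several instances. Then only a few edges lack an up-to-date instance, and these can be listed quickly.

\subsection{Other Related Work}
\paragraph{Related work on dynamic algorithms.}
Polylogarithmic bounds are known for deterministic amortized MSF~\cite{HLT} and for randomized worst-case connectivity~\cite{KKM,MP}. Parallel batch-dynamic algorithms for connectivity~\cite{AABD} and MSF~\cite{TDS} have polylogarithmic depth, but they are randomized and their work bounds are amortized.

\paragraph{Related work on short cycles and other tools.}
Short cycle decompositions were introduced by Chu et al.~\cite{CGP} and computed faster in~\cite{LSY,PY}. Parter and Yogev~\cite{PY} obtain a trade-off of the same shape as that of our sieve. Our application additionally needs the cycles to respect the weights. Matching one digit at a time is the idea behind the algorithms of Blum, Kalai and Wasserman~\cite{BKW} and Wagner~\cite{Wag}. Our clusters are a variant of Frederickson's~\cite{Fre}. Tolerating faults through many overlapping instances is in the spirit of~\cite{DK}, and our listing procedure follows the recursive decoding of Ngo, Porat and Rudra~\cite{NPR}.

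\subsection{Organization}
Section~\ref{sec:ds} describes the snapshots and their construction. Section~\ref{sec:par} uses them to prove Theorems~\ref{thm:erew} and~\ref{thm:crcw}. Section~\ref{sec:transfer} proves Theorem~\ref{thm:transfer}.

\section{The Snapshot Hierarchy}\label{sec:ds}

\subsection{Preliminaries}
\paragraph{The model.}
Words have $O(\log n)$ bits. A weight occupies $O(1)$ words and is only compared with other weights. The input graph is simple and initially edgeless, and a deletion is given a pointer returned by the corresponding insertion. No computation takes place between updates. We are given a bound $M\le\binom n2$ on the number of edges, which affects only space and initialization. We use the standard polylogarithmic-time routines for sorting, prefix sums, Euler tours, pointer jumping and transitive closure~\cite{Jaja}. On an EREW PRAM, $p$ items can be sorted in $O(\log p)$ time by $p$ processors~\cite{Cole}.

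\paragraph{Reduction to bounded degree.}
As in~\cite{Fre}, represent each input vertex by a path of copies joined by edges of weight $-\infty$, with one permanent copy and one copy for each incident edge. The copies come from a fixed set $V$ of $N=n+2M\le n^2$ vertices. Add a permanent Hamiltonian path on $V$ whose edges have weight $+\infty$. Break ties by the indices of the endpoints, and identify an edge with its weight and endpoints.

The resulting multigraph $G$ is always connected and has maximum degree at most $5$. The finite edges of its minimum spanning tree form the MSF of the input, and an input update becomes $O(1)$ updates of $G$. From now on we work with $G$. Let $G_t$ and $F_t$ be the graph and its minimum spanning tree after $t$ updates. Edges of $F_t$ are \emph{tree edges} at time $t$.

Update $t$ \emph{touches} at most two edges: the one inserted or deleted, and the one that leaves or enters the tree as a result. An edge that is not touched during $(s,t]$ has the same status (absent, tree or non-tree) at times $s$ and $t$. We maintain the current adjacency lists, with tree edges flagged. A cyclic \emph{log} records, for each recent update, the touched edges and the new adjacency lists of their endpoints.

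\paragraph{Parameters.}
Let $c_0<c_1$ be sufficiently large constants, and assume that $N$ is sufficiently large. Let $\Delta=\Theta(\log^{c_0}N)$ be a multiple of $4$. The algorithm has an integer parameter $b$ with $\log^{c_1}N\le b\le N$. Set
\[
L=\lceil\log_bN\rceil,\qquad g=b^4,\qquad \Delta_i=\Delta b^i,\qquad s_i=b^{12}\Delta_i\qquad(0\le i\le L).
\]
We write $\poly(b)$ for $b^{O(1)}$, and $[k]$ for $\{0,\dots,k-1\}$.

\subsection{The Data Structure}
\paragraph{Clusters.}
The \emph{ports} of a vertex set are the tree edges with exactly one endpoint in it. A \emph{cluster} is either a single vertex, or a set that induces a connected subgraph of the tree and has at most two ports. A \emph{hierarchy} is a rooted forest whose leaves are the vertices of $G$, in which every internal node is a cluster and is the disjoint union of between $2$ and $g$ children. The \emph{stack} of a vertex $v$ is the list of nodes containing $v$. An internal node $Y$ has a record that stores:
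\begin{itemize}
\item its children and its ports;
\item its \emph{bottleneck}, which is the heaviest edge on the tree path inside $Y$ between its two ports, if there is such an edge;
\item a \emph{routing table}. For a child $Y'$ and a target $z$ that is another child or a port of $Y$, the table gives the port through which the tree path from $Y'$ to $z$ leaves $Y'$.
\end{itemize}
The record remains correct as long as no touched edge has an endpoint in $Y$.

\emph{Opening} a hierarchy at $X\subseteq V$ gives the maximal nodes that are leaves or are disjoint from $X$. These nodes partition $V$, and every vertex of $X$ is one of them. Each of them is a root, or a child of a node on the stack of some $x\in X$.

\paragraph{Snapshots.}
A \emph{snapshot} $S$ has a level $i\in\{0,\dots,L\}$ and a time $t_S$. If $i<L$ it also has a \emph{parent}, which is a snapshot of level $i+1$ and time at most $t_S$. The \emph{chain} of $S$ consists of $S$ and its ancestors. The snapshot contains the following, all with respect to $F_{t_S}$.
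\begin{enumerate}
\item A partition of $V$ into clusters called \emph{pieces}. They are nodes of the parent's hierarchy, or the single vertices if $i=L$.
\item A hierarchy, obtained from the subtrees rooted at the pieces by placing at most one new node above each piece. Old records are shared with the ancestors. Thus a stack has at most $L+1$ internal nodes.
\item A partition of $V$ into \emph{blocks}. A block is a union of at most $g$ pieces and induces a connected subgraph of the tree.
\item A set $A_S$ of non-tree edges, each endpoint of which is a piece by itself. These edges form a multigraph $H_S$ on the blocks, possibly with loops, of maximum degree at most $5g$.
\item A set $C_S\subseteq A_S$ of \emph{kept} edges, each endpoint of which is a root by itself.
\item A table, indexed by node addresses, that gives for each piece its block, the new node above it (if any), and its index among that node's children. Entries are validated by cross pointers to the list of pieces, so the table never needs clearing.
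\end{enumerate}
A snapshot of level $0$ also stores a record for a \emph{top node} $V$, whose children are all the roots. We regard the top node as part of every stack of that snapshot.

\begin{lemma}\label{lem:stack}
Given $S$ and a vertex $v$, one processor can compute in $O(L)$ steps the stack of $v$ in $S$, and the block of $v$ in every snapshot of the chain of $S$.
\end{lemma}
\begin{proof}
Start with the stack $(v)$ and go through the chain from level $L$ down to $S$. At each snapshot, pop nodes until a piece of that snapshot is reached. Read its block, and push the new node above it if there is one. There are $O(L)$ pushes, and hence $O(L)$ pops.
\end{proof}

\paragraph{Monitors.}
Each snapshot $S$ has a \emph{monitor}. It chooses $C_S$, and it may \emph{release} edges of $A_S$ at later updates, possibly more than once. An edge of $A_S\setminus C_S$ is \emph{held} by $S$ at time $t$ if it was not released by $S$ during $(t_S,t]$. If $S$ has $\nu$ blocks, we require:
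\begin{enumerate}
\item[(M1)] $|C_S|\le b^2\nu$.
\item[(M2)] At most $b^6$ edges are released at any update. Given an update and an index $j$, one processor can find the $j$th of them in $O(L)$ steps.
\end{enumerate}
A block of $S$ has \emph{failed} by time $t$ if an edge with an endpoint in it was deleted during $(t_S,t]$. An edge $e\in A_S$ is \emph{covered} at time $t$ if $H_S$ has a closed walk that uses $e$ exactly once, otherwise uses only lighter edges, and visits no failed block.

\begin{lemma}\label{lem:covered}
An edge that is covered at time $t$ is not in $F_t$.
\end{lemma}
\begin{proof}
Lift the closed walk to $G_{t_S}$ by joining consecutive edges with tree paths inside the blocks. The lifted walk uses $e$ exactly once, so it contains a cycle $Z$ through $e$. The heaviest edge of $Z$ is not in $F_{t_S}$. It is therefore an edge of the original walk, and so it is $e$. All vertices of $Z$ lie in blocks that have not failed. Hence $Z$ is a cycle of $G_t$, and its heaviest edge is not in $F_t$.
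\end{proof}

\begin{invariant}\label{inv}
The hierarchy of a level-$i$ snapshot $S$ has at most $s_i$ roots. Every non-tree edge of $G_{t_S}$ is in $C_S$, or is held at time $t_S$ by a snapshot in the chain of $S$.
\end{invariant}

For $t\ge t_S$, let $\Lambda(S,t)$ be the list consisting of $C_S$, the edges touched during $(t_S,t]$, and the edges released during $(t_S,t]$ by the chain of $S$. A non-tree edge of $G_t$ that was not touched was also a non-tree edge at time $t_S$. So Invariant~\ref{inv} gives:
\begin{equation}\label{eq:list}
\text{every non-tree edge of $G_t$ is in $\Lambda(S,t)$ or is held at time $t$ by the chain of $S$.}
\end{equation}

\paragraph{The schedule.}
There is a level-$i$ snapshot for every time $t$ divisible by $\Delta_i$. Those of time $0$ are built during initialization, from level $L$ down, and are \emph{ready} at once. For $t>0$ the snapshot is built by a \emph{job}, which performs one parallel step at the end of each update, starting with update $t+1$. It is declared ready at time $t+\Delta_i$.

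The parent is the latest level-$(i+1)$ snapshot that is ready at time $t$, so its time exceeds $t-2\Delta_{i+1}$. A snapshot is discarded at time $t+4\Delta_i$. Since $2\Delta_{i+1}+4\Delta_i\le4\Delta_{i+1}$, a parent outlives its children. At most five snapshots of each level exist at once, and the log needs only $O(\Delta_L)$ entries.

Call a computation of a level-$i$ job \emph{light} if $b^i\poly(b)$ CREW processors can do it in $\log^{O(1)}N$ time. Then $\poly(b)$ processors, each simulating $b^i$ of them, do it in $b^i\log^{O(1)}N$ steps. The exponents of $\log N$ below do not depend on $c_0$. We choose $c_0$ so that all light computations of a job together take at most $\Delta_i/4$ steps.

\subsection{Partitioning a Tree}
The next lemma is standard; we include the proof for completeness.

\begin{lemma}\label{lem:part}
Consider a tree with $q$ nodes, maximum degree at most $5$, and $x$ marked nodes. Using $O(q)$ processors and $\log^{O(1)}q$ time, we can partition it into $O(1+x+q/g)$ connected parts of at most $g$ nodes each. Every marked node is a part by itself, and at most two edges leave any part with more than one node.
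\end{lemma}
\begin{proof}
Root the tree and mark the root. Also mark the node at every $\lfloor g/2\rfloor$th position of an Euler tour. Then close the marked set under lowest common ancestors, which at most doubles it. The parts are the marked nodes and the components of unmarked nodes. Each component hangs from a marked node, which gives the bound on their number.

If a component had edges to two marked children, their lowest common ancestor would lie in the component, which is impossible. So at most two edges leave a component. The tour therefore visits it in at most two stretches, each shorter than $g/2$.

The closure consists of the marked nodes and the nodes with marks in at least two child subtrees. It is found by prefix sums on the tour. The components are found by pointer jumping.
\end{proof}

\subsection{The Sieve}
\begin{lemma}\label{lem:sieve}
Let $H$ be a multigraph with $\nu$ vertices, $m$ edges and distinct weights, and direct its edges arbitrarily. Let $h$ assign to each vertex a string in $[b]^r$. There are a set $C$ of at most $rb\nu$ edges and, for every edge $e\notin C$, an undirected walk $W_e$ of length $2^r$, such that:
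\begin{enumerate}
\item[(i)] $W_e$ ends at the head of $e$, and its two ends have the same value of $h$;
\item[(ii)] $W_e$ uses $e$ exactly once and otherwise uses only lighter edges;
\item[(iii)] every edge is used at most $2^r$ times by all the walks together.
\end{enumerate}
They can be computed by $O(2^r m+\nu)$ processors in time polynomial in $r$ and $\log(m+\nu)$.
\end{lemma}
\begin{proof}
We perform $r$ phases. After $j$ phases, every edge $e$ not yet in $C$ has a walk $W_e$ of length $2^j$ that ends at the head of $e$ and satisfies (ii). The strings of its two ends agree in the first $j$ digits, and every edge is used at most $2^j$ times in total. For $j=0$, take $C=\emptyset$ and let $W_e$ be $e$ itself.

In phase $j+1$, the \emph{key} of $e$ consists of the first vertex of $W_e$ and digit $j+1$ of the string of its last vertex. Sort the edges of each key by weight, and move the lightest one to $C$. There are at most $b\nu$ keys. Every other edge $e$ has an immediate predecessor $e'$ with the same key. Its new walk is the old $W_{e'}$ reversed, followed by the old $W_e$.

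Both ends of the new walk agree in their first $j$ digits with the common first vertex of the two old walks. They agree with each other in digit $j+1$ because the keys are equal. Every edge of the old $W_{e'}$ is at most as heavy as $e'$, and so is lighter than $e$. Thus (ii) is preserved. Each old walk is used in at most two new walks, so the total use of an edge at most doubles. A phase consists of one sort and the copying of walks.
\end{proof}

\begin{lemma}\label{lem:watch}
If $b\ge2^{\sqrt{\log N}}$, there is a monitor satisfying (M1) and (M2) whose held edges are always covered. If $S$ has level $i$ and $b^i\poly(b)$ pieces, setting up the monitor is light.
\end{lemma}
\begin{proof}
Here $L\le\sqrt{\log N}+1$, so $2^L\le2b$. Give the blocks distinct strings in $[b]^L$ and apply Lemma~\ref{lem:sieve} to $H_S$ with $r=L$. By (i) all the walks are closed. Let $C_S=C$. Its size is at most $Lb\nu\le b^2\nu$.

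The \emph{watch list} of a block consists of the edges $e$ for which $W_e$ visits that block. Such a walk uses one of the at most $5g$ edges at the block. By (iii), the list has length at most $5g\cdot2^L\le10b^5$. The lists are built by sorting.

When an edge is deleted, the monitor releases the watch lists of the blocks of its two endpoints. This needs no computation at that time, because any released edge can be found from the log by Lemma~\ref{lem:stack}. This proves (M2). If $e$ is held, then no block on $W_e$ has failed, so $e$ is covered by (ii).
\end{proof}

\subsection{Building a Snapshot}
\begin{lemma}\label{lem:build}
Suppose that all monitors satisfy (M1) and (M2). Then every snapshot can be built so that Invariant~\ref{inv} holds. A level-$i$ snapshot has at most $2bs_i$ pieces, and apart from setting up its monitor, its construction is light.
\end{lemma}
\begin{proof}
Let $S$ have level $i$ and time $t$. By induction, its parent $R$, if any, satisfies the invariant. Each level has a private copy of the adjacency lists. The job first brings this copy to time $t$ by applying, for each vertex, its last log entry in $(t-\Delta_i,t]$.

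\emph{Pieces.}
If $i=L$, the pieces are the $N\le s_L$ vertices, and $A_S$ consists of all non-tree edges. Otherwise, let $A_S$ consist of the edges of $\Lambda(R,t)$ that are non-tree edges of $G_t$. Let $X$ be the set of endpoints of all edges in $\Lambda(R,t)$. The pieces are obtained by opening the hierarchy of $R$ at $X$. No touched edge has an endpoint in a piece with more than one vertex. Hence the pieces are clusters at time $t$, and all records at or below them are correct.

The endpoints of $C_R$ are already roots. By (M2), the number of other vertices in $X$ is at most
\[
2\Delta_{i+1}\cdot2\bigl(2+(L+1)b^6\bigr)\le b^7\Delta_{i+1}.
\]
Each contributes at most $(L+1)g\le b^5$ pieces that are not roots of $R$. So the number of pieces is at most $s_{i+1}+b^{12}\Delta_{i+1}=2bs_i$. To compute them, find the stacks of $X$ by Lemma~\ref{lem:stack} and list the roots together with the children of the nodes on these stacks. Then sort, and remove duplicates and the internal nodes on these stacks.

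\emph{Blocks.}
Contracting the pieces in $F_t$ gives a tree of maximum degree at most $5$, which we construct by sorting the ports. Apply Lemma~\ref{lem:part} to it with no marked nodes, and let the parts be the blocks. Their number is $\nu=O(bs_i/g)=O(s_i/b^3)$. Now set up the monitor. By (M1), $|C_S|=O(s_i/b)$.

\emph{The hierarchy.}
Apply Lemma~\ref{lem:part} to the same tree again, marking the endpoints of $C_S$. This gives $O(s_i/b)\le s_i$ parts, which become the roots. A part with one piece is that piece. A part with several pieces has at most two ports, and becomes a new node. Its bottleneck is the heaviest among the edges between children on the path joining its ports and the bottlenecks of the children on that path. Thus its record is determined by a tree on at most $g$ children, and $\poly(b)$ processors compute it by transitive closure. At level $0$ the top node has at most $s_0=\poly(b)$ children and is treated in the same way.

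\emph{The invariant.}
Every edge of $A_S$ is in $C_S$ or is held by $S$ at time $t$. Every other non-tree edge of $G_t$ is held by the chain of $R$, by~\eqref{eq:list}. All lists above have length $b^i\poly(b)$, so the construction is light.
\end{proof}

\section{Parallel Dynamic MSF - Proof of Theorems~\ref{thm:erew} and~\ref{thm:crcw}}\label{sec:par}
Throughout this section $t$ updates have been completed, and $S$ is the latest level-$0$ snapshot that is ready. Thus $t-t_S<2\Delta$.

\subsection{Rounds}
In a \emph{round of length $k$}, each processor performs $O(k)$ steps of private computation and reading from shared memory, during which nothing is written there. Then each processor writes at most one shared cell, and processors that write the same cell write the same value. On a common CRCW PRAM a round takes $O(k)$ time.

\begin{lemma}\label{lem:round}
An EREW PRAM with $O(p^2)$ processors can execute a round of length $k$ for $p$ processors in $O(k+\log p)$ time. The memory grows by a factor of $O(p)$.
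\end{lemma}
\begin{proof}
Keep $p$ identical copies of the shared memory, and let processor $j$ read only from copy $j$. To perform the writes, sort them by address and remove duplicates. Broadcast each remaining write to $p$ helpers, which apply it to the $p$ copies. This takes $O(\log p)$ time, and no cell is accessed concurrently.
\end{proof}

The lightest or heaviest edge of a list of length $\poly(b)$ can be found in $O(1)$ rounds of length $1$. One processor for each pair of entries marks the loser of their comparison, if there is one. All unmarked entries then name the same edge.

\subsection{Path Queries}
We first query the tree of the snapshot, and then correct for the recent updates.

\begin{lemma}\label{lem:old}
Given an edge $f$ and vertices $x,y$, one processor can decide in $O(L)$ steps whether $f$ lies on the path from $x$ to $y$ in $F_{t_S}$.
\end{lemma}
\begin{proof}
Let $a$ be an endpoint of $f$. The answer is yes exactly when $f$ is the first edge of one, but not both, of the paths from $a$ to $x$ and from $a$ to $y$. So it suffices to find the first edge of the path from $a$ to a vertex $x\ne a$.

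Compute the stacks of $a$ and $x$ by Lemma~\ref{lem:stack}, and find their lowest common node. Its routing table gives the port through which the path leaves the child containing $a$. Now descend the stack of $a$. Given the port through which the path leaves a node, the routing table of that node gives the port through which it leaves the next one. At the leaf $a$ this port is the desired edge.
\end{proof}

\begin{lemma}\label{lem:new}
Given $\poly(b)$ triples $(f,u,v)$, we can decide for each of them whether $f$ lies on the path from $u$ to $v$ in $F_t$. This takes $\poly(b)$ processors, $O(1)$ rounds of length $L$, and $O(\log\log N)$ rounds of length $1$. If $b\ge2^{\sqrt{\log N}}$, then $O(1)$ rounds suffice in total.
\end{lemma}
\begin{proof}
The triples are handled independently. We must decide whether $u$ and $v$ are disconnected in $F_t-f$. Let $B$ consist of $f$ and the edges touched during $(t_S,t]$. Then $F_t\setminus B=F_{t_S}\setminus B$. Define a graph $\Gamma$ whose vertices are $u$, $v$ and the endpoints of $B$. Join $x$ and $y$ if they are the endpoints of an edge of $F_t-f$, or if the path between them in $F_{t_S}$ avoids $B$.

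Every edge of $\Gamma$ corresponds to a path in $F_t-f$. Conversely, a path from $u$ to $v$ in $F_t-f$ consists of edges of $B$ and of segments in $F_{t_S}\setminus B$ that join vertices of $\Gamma$. Hence $u$ and $v$ are connected in $F_t-f$ exactly when they are connected in $\Gamma$.

The graph $\Gamma$ has $k=O(\Delta)$ vertices. We build its adjacency matrix, with ones on the diagonal, by running Lemma~\ref{lem:old} once for each pair of vertices and each edge of $B$. Repeated squaring then gives its transitive closure in $O(\log k)=O(\log\log N)$ rounds of length $1$.

Suppose that $b\ge2^{\sqrt{\log N}}$. We use the familiar argument of Nepomnja\v{s}\v{c}i\u{\i}~\cite{Nep}. Let $\lambda=\lfloor\log^{1/3}N\rfloor$, so that $k^{\lambda+1}\le b$. Assign $\lambda$ processors to each sequence of $\lambda+1$ vertices, to check whether it is a walk. This raises the matrix to the power $\lambda$ in $O(1)$ rounds. Since $k\le\lambda^{O(1)}$, a constant number of repetitions gives the transitive closure.
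\end{proof}

\subsection{Graph Updates}\label{sec:updates}
\begin{proof}[Proof of Theorems~\ref{thm:erew} and~\ref{thm:crcw}]
Let $b\ge2^{\sqrt{\log N}}$ and use the monitors of Lemma~\ref{lem:watch}. By Lemma~\ref{lem:build}, every job finishes on time. We describe update $t+1$. The lists below may contain repeated, irrelevant or empty entries, so each position can be assigned to a processor in advance.

\emph{Edge insertion.}
To insert $e=(u,v)$, we need the heaviest edge $f$ on the path from $u$ to $v$ in $F_t$. Let $X$ consist of $u$, $v$ and the endpoints of the edges touched during $(t_S,t]$. Consider every child of every node on the stack of a vertex of $X$, including the top node. If the child is a leaf, list its incident edges in $F_t$. Otherwise list its stored ports and bottleneck. The list has length $\poly(b)$, and by Lemma~\ref{lem:stack} it is produced in $O(1)$ rounds of length $L$.

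The children considered include all the nodes obtained by opening the hierarchy at $X$. These nodes partition $V$ into clusters whose records are correct at time $t$, and $u$ and $v$ are among them. The path crosses any other such cluster that it meets from one port to another. So $f$ is a port or a bottleneck of one of them, and it is on the list.

Use Lemma~\ref{lem:new} to discard the listed edges that are not on the path. The heaviest remaining edge is $f$. If $f$ is heavier than $e$, then $e$ replaces it in the tree. A connectivity query is answered by the same search, since two input vertices are connected exactly when the heaviest edge between their permanent copies does not have weight $+\infty$.

\emph{Edge deletion.}
Deleting a non-tree edge does not change the tree. Suppose that a tree edge $f$ is deleted, and let $e$ be the edge that replaces it in $F_{t+1}$. List $\Lambda(S,t)$ together with the edges released by the chain of $S$ at update $t+1$. This list has length $\poly(b)$, and by (M2) it is produced in $O(1)$ rounds of length $L$.

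If $e$ were not on the list, then by~\eqref{eq:list} it would be held at time $t+1$. It would then be covered by Lemma~\ref{lem:watch}, contradicting Lemma~\ref{lem:covered}. So $e$ is on the list. Retain the listed edges that are non-tree edges of $G_t$ and whose endpoints are joined in $F_t$ by a path containing $f$, using Lemma~\ref{lem:new}. These edges cross the cut defined by $f$, and the lightest of them is $e$.

\emph{Time cost.}
The update ends by changing the adjacency lists, writing the log, and performing one step of each of the $L+1$ jobs. In total it consists of $O(1)$ rounds of length $L$ on $p=\poly(b)$ processors.

For Theorem~\ref{thm:erew}, take $b=\lceil2^{\sqrt{\log N}}\rceil$. By Lemma~\ref{lem:round} the time is $O(L+\log b)=O(\sqrt{\log n})$, and the number of processors is $2^{O(\sqrt{\log n})}$.

For Theorem~\ref{thm:crcw}, let $a$ be a constant with $p\le b^a$, and take $b=\lfloor P^{1/a}\rfloor$. If $c$ is large enough then $b\ge2^{\sqrt{\log N}}$, and the time is $O(L)=O(\log n/\log P)$.

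In both cases the space and the work of initialization are $(n+M)\poly(b)$.
\end{proof}

\section{From Sequential to Parallel - Proof of Theorem~\ref{thm:transfer}}\label{sec:transfer}
Let $\A$ be a sequential algorithm with update time $T$. Assume for now that it is deterministic. If $T>2^{\sqrt{\log N}}$, then Theorem~\ref{thm:erew} already gives the result. Otherwise set $b=\lceil T\log^{c_1}N\rceil$. We keep the snapshots of Section~\ref{sec:ds} and replace only their monitors. The new monitor may hold an edge that is not covered, but it can list all such edges on demand.

We use the following explicit expanders. The statement is the case $\alpha=1$, $\epsilon=1/2$ of the construction of Guruswami, Umans and Vadhan.

\begin{lemma}[\cite{GUV}]\label{lem:guv}
For every $K\le N$ there are $D=O(\log^4N)$ and a map $\Phi:[N]\times[D]\to[D^2K^2]$, computable in $\log^{O(1)}N$ time, such that $|\Phi(U\times[D])|\ge D|U|/2$ for every $U\subseteq[N]$ with $|U|\le K$.
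\end{lemma}

Take $K=5b^{20}$, which is at most $N$ because $b=2^{O(\sqrt{\log N})}$. Then $D^2K^2\le b^{41}$, so a value of $\Phi$ is a string in $[b]^{41}$. We tabulate $\Phi$ during initialization.

\subsection{The Instances}
Fix a level-$i$ snapshot $S$ with $\nu$ blocks, and direct the edges of $H_S$ arbitrarily. Name the blocks by distinct integers in $[N]$, written with $\beta$ bits, where $\beta$ is the least power of two that is at least $\log N$. For a dyadic interval $I$ of bit positions, let $B_I\in[N]$ be the integer formed by the bits of the name of $B$ in $I$. A \emph{view} is a pair $(I,y)$ with $y\in[D]$. There are $J=O(\log^5N)$ views.

\paragraph{Setting up.}
For each view $(I,y)$, apply Lemma~\ref{lem:sieve} to $H_S$ with $r=41$ and $h(B)=\Phi(B_I,y)$. For each $z\in[b]^{41}$, the \emph{instance} $(I,y,z)$ is a multigraph on the blocks with $h(B)=z$. For every walk $W_e$ that ends at such a block, the instance has an edge with the weight of $e$ joining the two ends of $W_e$. By property~(i), both ends belong to the instance.

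An instance is \emph{large} if it has more than $\nu/b^{20}$ vertices. A view has fewer than $b^{20}$ large instances, and we ignore them. Every other instance gets its own processor, which runs $\A$ on it in private memory. To give $\A$ a simple graph, omit loops and subdivide each edge into one half with its weight and one half lighter than all original edges. Deleting an edge means deleting its first half. Weights are replaced by their ranks.

Since $\nu\le2b^{13}\Delta_i$, such an instance has size $O(g\nu/b^{20})=O(\Delta_i/b^3)$. Its processor inserts all its edges within $O(T\Delta_i/b^3)\le\Delta_i/4$ steps. Everything else, including sorting the walks by the blocks they visit, is light. So the job finishes within $\Delta_i/2$ steps.

Let $C_S$ consist of the sets $C$ returned by the sieve in all views, together with the edges $e$ that correspond to the initial MSFs of the instances that are not large. Then $|C_S|\le J(41b+1)\nu\le b^2\nu$, which is (M1).

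\paragraph{Processing deletions.}
To \emph{deliver} the deletion of an edge of $G$, find the blocks of its endpoints. In every view, consider each walk $W_e$ that visits one of these blocks. By property~(iii) there are $O(g)$ of them per view. Release $e$. Unless the instance containing $W_e$ is large, append to its queue a request to delete the corresponding edge.

After time $t_S+\Delta_i/2$, the monitor delivers up to two deletions per update, in order, starting with the first one after $t_S$. It has caught up by the time $S$ is ready. From then on, each deletion is delivered at the start of its own update. Snapshots of time $0$ do this from the beginning.

After the deliveries of an update, every instance with an unfinished request performs one step, and is called \emph{busy} at that update. A request takes $O(T)$ steps, and a request for an absent edge is skipped. When $\A$ reports a replacement edge, the monitor releases the corresponding edge of $A_S$. The edges released at each update are stored in an array.

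\begin{lemma}\label{lem:busy}
At any update, each view has $O(gT\log N)$ busy instances. The monitor satisfies (M2).
\end{lemma}
\begin{proof}
One update adds at most $W=O(gT)$ steps of work to the queues of a view. For a busy instance, let $\tau$ be the largest number such that it was busy at each of the last $\tau$ updates. It had no unfinished request before them, so it received at least $\tau$ steps of work during them. The last $2^{j+1}$ updates added at most $2^{j+1}W$ steps in total. Hence at most $2W$ instances have $2^j\le\tau<2^{j+1}$. Since $\tau\le4\Delta_L$, there are $O(\log N)$ values of $j$.

A busy instance releases at most one edge per update. So an update releases $O(Jg+JgT\log N)\le b^6$ edges.
\end{proof}

\subsection{Suspect Edges}
An instance is \emph{unavailable} if it is large or busy. By Lemma~\ref{lem:busy}, a view has at most $2b^{20}$ unavailable instances. Call $x\in[N]$ \emph{bad for $I$} if the instance $(I,y,\Phi(x,y))$ is unavailable for every $y\in[D]$. A block $B$ is \emph{suspect} if $B_I$ is bad for $I$ for every dyadic interval $I$. An edge of $A_S$ is suspect if its head is.

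\begin{lemma}\label{lem:suspect}
Once $S$ is ready, every edge held by $S$ is covered or suspect. There are $\poly(b)$ suspect edges, and an EREW PRAM can list them in $O(\log b\log\log N)$ time with $\poly(b)$ processors.
\end{lemma}
\begin{proof}
\emph{Covering.}
Let $e$ be held and not suspect. In some view, the instance containing the head of $e$ is available. Since $e\notin C_S$, it has a walk $W_e$ in this view. All deletions have been delivered and $e$ was not released, so $W_e$ visits no failed block. If $W_e$ is closed, then $e$ is covered.

Otherwise $W_e$ is an edge of the instance. The instance has no unfinished request, so its current edges are exactly its non-closed walks that visit no failed block. Every edge in its current MSF was kept or released. Therefore $W_e$ is not in that MSF, and its ends are joined by a path of lighter edges of the instance. Replace these edges by their walks. By property~(ii), those walks use only edges lighter than $e$. Together with $W_e$ they form a closed walk that covers $e$.

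\emph{Listing.}
Suppose that $K$ integers are bad for the same $I$. By Lemma~\ref{lem:guv}, $\Phi$ takes at least $DK/2>2b^{20}D$ values on them. But each of these values is the index of an unavailable instance in one of the $D$ views $(I,y)$, and there are at most $2b^{20}D$ such instances. So fewer than $K$ integers are bad for $I$.

Let $U_I$ be the set of bit strings on $I$ whose restriction to every dyadic subinterval $I'\subseteq I$, including $I$ itself, is an integer in $[N]$ that is bad for $I'$. Then $|U_I|<K$. If $I$ is a single position, compute $U_I$ by testing both bits. Otherwise test the fewer than $K^2$ concatenations of strings from the sets for the two halves of $I$. A test reads $D$ flags, one per processor.

We handle all intervals of one length together, using $O(1)$ rounds of length $1$ and a compaction by prefix sums. This takes $O(\log b)$ time, and there are $O(\log\log N)$ lengths. The set for the full interval contains the names of all suspect blocks. Each of these fewer than $K$ blocks has at most $5g$ incident edges.
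\end{proof}

\subsection{Graph Updates}
\begin{proof}[Proof of Theorem~\ref{thm:transfer}]
The new monitors satisfy (M1) and (M2), so Lemma~\ref{lem:build} and~\eqref{eq:list} still hold. Each update begins by advancing the at most $5(L+1)$ existing monitors.

\emph{Edge insertion.}
The procedure of Section~\ref{sec:updates} does not use the monitors, and is unchanged.

\emph{Edge deletion.}
Add to the list of Section~\ref{sec:updates} the suspect edges of all snapshots in the chain of the current level-$0$ snapshot. All these snapshots are ready. If the replacement edge is not on the original list, then it is held at time $t+1$. It is not covered, by Lemma~\ref{lem:covered}, so it is suspect, by Lemma~\ref{lem:suspect}. Thus it is on the extended list, and it is found as before.

\emph{Time cost.}
Advancing the monitors takes $O(1)$ rounds of length $L$, together with sorting and prefix sums on $\poly(b)$ requests to place them in the queues. Sorting and prefix sums run in scratch memory in $O(\log b)$ time, and one round writes their results to the shared memory. By Lemmas~\ref{lem:round}, \ref{lem:new} and~\ref{lem:suspect}, an update takes $O(L+\log b\log\log N)$ time. We have $L=O(\log N/\log\log N)$ and $\log b=O(\sqrt{\log N})$, so this is $O(\log n/\log\log n)$.

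The number of processors is $\poly(b)=(T\log n)^{O(1)}$. Initialization takes $(n+M)\poly(b)$ work. The private memories of $\A$ have polynomial address ranges, and are reused by lazy initialization.

\emph{Randomization.}
If $\A$ is randomized, let each instance run $O(\log N)$ independent copies and take the majority of their answers. Cut off or pad each operation of each copy to a fixed number of steps. This multiplies $T$ by $O(\log N)$.

Fix the adversary's random choices, and consider the execution in which every majority is correct. Since the MSF is unique, that execution does not depend on the coins of $\A$. In particular, it gives each instance a fixed sequence of operations. By a Chernoff bound, most copies of an instance succeed on its whole sequence, except with probability $N^{-a}$ for any desired constant $a$. A union bound over the polynomially many instances shows that, with high probability, the real execution coincides with this one.
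\end{proof}

\section{Conclusion}
Dynamic MSF can be maintained deterministically on an EREW PRAM in $O(\sqrt{\log n})$ worst-case time with $2^{O(\sqrt{\log n})}$ work. With randomization, polylogarithmic work suffices for $O(\log n/\log\log n)$ time. Deterministic polylogarithmic work remains open, and by Corollary~\ref{cor} it is equivalent to the corresponding sequential question. We also leave open whether the time $O(\log n/\log P)$ of Theorem~\ref{thm:crcw} is optimal for $P$ processors.

\begin{thebibliography}{99}
\small
\bibitem{AABD} U.~A. Acar, D.~Anderson, G.~E. Blelloch, and L.~Dhulipala. Parallel batch-dynamic graph connectivity. In \emph{SPAA}, 2019.
\bibitem{BKW} A.~Blum, A.~Kalai, and H.~Wasserman. Noise-tolerant learning, the parity problem, and the statistical query model. \emph{J. ACM}, 50(4), 2003.
\bibitem{CGP} T.~Chu, Y.~Gao, R.~Peng, S.~Sachdeva, S.~Sawlani, and J.~Wang. Graph sparsification, spectral sketches, and faster resistance computation, via short cycle decompositions. In \emph{FOCS}, 2018.
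\bibitem{CGL} J.~Chuzhoy, Y.~Gao, J.~Li, D.~Nanongkai, R.~Peng, and T.~Saranurak. A deterministic algorithm for balanced cut with applications to dynamic connectivity, flows, and beyond. In \emph{FOCS}, 2020.
\bibitem{Cole} R.~Cole. Parallel merge sort. \emph{SIAM J. Comput.}, 17(4), 1988.
\bibitem{DF} S.~K. Das and P.~Ferragina. An $o(n)$ work EREW parallel algorithm for updating MST. In \emph{ESA}, 1994.
\bibitem{DK} M.~Dinitz and R.~Krauthgamer. Fault-tolerant spanners: better and simpler. In \emph{PODC}, 2011.
\bibitem{EGIN} D.~Eppstein, Z.~Galil, G.~F. Italiano, and A.~Nissenzweig. Sparsification: a technique for speeding up dynamic graph algorithms. \emph{J. ACM}, 44(5), 1997.
\bibitem{Fer} P.~Ferragina. An EREW PRAM fully-dynamic algorithm for MST. In \emph{IPPS}, 1995.
\bibitem{Fre} G.~N. Frederickson. Data structures for on-line updating of minimum spanning trees, with applications. \emph{SIAM J. Comput.}, 14(4), 1985.
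\bibitem{GUV} V.~Guruswami, C.~Umans, and S.~Vadhan. Unbalanced expanders and randomness extractors from Parvaresh--Vardy codes. \emph{J. ACM}, 56(4), 2009.
\bibitem{HLT} J.~Holm, K.~de Lichtenberg, and M.~Thorup. Poly-logarithmic deterministic fully-dynamic algorithms for connectivity, minimum spanning tree, 2-edge, and biconnectivity. \emph{J. ACM}, 48(4), 2001.
\bibitem{Jaja} J.~J\'aJ\'a. \emph{An Introduction to Parallel Algorithms}. Addison-Wesley, 1992.
\bibitem{KKM} B.~M. Kapron, V.~King, and B.~Mountjoy. Dynamic graph connectivity in polylogarithmic worst case time. In \emph{SODA}, 2013.
\bibitem{KPR} T.~Kopelowitz, E.~Porat, and Y.~Rosenmutter. Improved worst-case deterministic parallel dynamic minimum spanning forest. In \emph{SPAA}, 2018. arXiv:1805.06151.
\bibitem{LSY} Y.~P. Liu, S.~Sachdeva, and Z.~Yu. Short cycles via low-diameter decompositions. In \emph{SODA}, 2019.
\bibitem{MP} S.~Meierhans and M.~Probst Gutenberg. Dynamic connectivity with expected polylogarithmic worst-case update time. arXiv:2510.08297, 2025.
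\bibitem{MPY} S.~Meierhans, M.~Probst Gutenberg, and Y.-C. Yeh. Dynamic connectivity, minimum spanning tree, and 2-edge connectivity with polylogarithmic worst-case update time. In \emph{FOCS}, 2026. arXiv:2610.00491.
\bibitem{NSW} D.~Nanongkai, T.~Saranurak, and C.~Wulff-Nilsen. Dynamic minimum spanning forest with subpolynomial worst-case update time. In \emph{FOCS}, 2017.
\bibitem{Nep} V.~A. Nepomnja\v{s}\v{c}i\u{\i}. Rudimentary predicates and Turing calculations. \emph{Soviet Math. Dokl.}, 11, 1970.
\bibitem{NPR} H.~Q. Ngo, E.~Porat, and A.~Rudra. Efficiently decodable error-correcting list disjunct matrices and applications. In \emph{ICALP}, 2011.
\bibitem{PY} M.~Parter and E.~Yogev. Optimal short cycle decomposition in almost linear time. In \emph{ICALP}, 2019.
\bibitem{SS} J.~Schmidt and T.~Schwentick. Dynamic constant time parallel graph algorithms with sub-linear work. In \emph{MFCS}, 2023. arXiv:2307.10107.
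\bibitem{TDS} T.~Tseng, L.~Dhulipala, and J.~Shun. Parallel batch-dynamic minimum spanning forest and the efficiency of dynamic agglomerative graph clustering. In \emph{SPAA}, 2022.
\bibitem{Wag} D.~Wagner. A generalized birthday problem. In \emph{CRYPTO}, 2002.
\end{thebibliography}

\end{document}
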